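\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\PB}{\mathfrak{PB}}
\newcommand{\Br}{\mathfrak{Br}}
\newcommand{\lt}{\rightsquigarrow}

\begin{document}

\title[Partitioned binary relations and determinization]
{Partitioned binary relations and\\ determinization of two-way automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that products of arbitrarily many partitioned binary relations on
$n$ points can be evaluated by a two-way deterministic finite automaton with
$2^{O(n\log^3n)}$ states. Hence every $n$-state two-way nondeterministic
automaton has a two-way deterministic equivalent of this size. This replaces
the classical bound $2^{O(n^2)}$. Together with a recent lower bound, it shows
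that the cost of determinization, asked for by Sakoda and Sipser, is
$2^{n^{1+o(1)}}$. We also obtain the same estimate for the least degree of a
Brauer monoid which has the monoid of partitioned binary relations as a divisor.
\end{abstract}
\maketitle

\section{Introduction and description of the results}\label{s1}

The Brauer monoid $\Br_n$ (see \cite{Br}), the partition monoid and the monoid
of binary relations are basic examples in representation theory and semigroup
theory. Martin and Mazorchuk \cite{MM} placed all of them inside the monoid
$\PB_n$ of partitioned binary relations, which has $2^{4n^2}$ elements. The same
composition describes how a two-way nondeterministic finite automaton behaves
on a concatenation of inputs, see \cite{Bi}. Deterministic two-way automata can
be described by Brauer diagrams. Comparing $\PB_n$ with the classical diagram
monoids is thus an algebraic form of the problem posed by Sakoda and Sipser
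\cite{SS} in 1978: find the least number $D(n)$ such that every $n$-state two-way
nondeterministic automaton, over any finite alphabet, is equivalent to a two-way
deterministic automaton with at most $D(n)$ states.

The best bounds we know of in the literature are
\begin{displaymath}
2^{\Omega(n)}\leq D(n)\leq 2^{O(n^2)}.
\end{displaymath}
The upper bound comes from Shepherdson's construction \cite{Sh} of 1959. The
lower bound was proved in 2026 in \cite{OA}. Here we show that the exponent in
the lower bound is correct up to logarithmic factors. We prove the following:
\begin{itemize}
\item Products in $\PB_n$ can be evaluated by a two-way deterministic automaton
with $2^{O(n\log^3n)}$ states (Theorem~\ref{thmprod}).
\item We have $D(n)\leq 2^{O(n\log^3n)}$, and hence $D(n)=2^{n^{1+o(1)}}$
(Theorem~\ref{thmdet}).
\item The monoid $\PB_n$ is a quotient of a submonoid of a Brauer monoid of
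degree $2^{O(n\log^3n)}$, and the least such degree is $2^{n^{1+o(1)}}$
(Theorem~\ref{thmbrauer}).
\end{itemize}

An automaton of this size cannot remember a single element of $\PB_n$, nor a
position in its input. Our automaton works with a factorization of the input
into nested blocks, of depth $O(n)$, which it recomputes whenever needed. Two
ideas keep its memory small. First, a walk which uses many strands at one level
of the factorization leaves correspondingly fewer strands to be considered at
the lower levels, so the costs of the levels telescope (Theorem~\ref{thmeval}).
Second, $d$ consecutive levels can be found from approximate products, and the
accuracy required costs only about $d$ bits, up to logarithmic factors. The
factorization can therefore be built by repeated doubling
(Theorem~\ref{thmforest}).

Two-way motion is essential for our bound. A one-way deterministic simulation
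needs $2^{n^2-O(n)}$ states, while a one-way nondeterministic one needs only
$2^{O(n)}$, see \cite{Ka}. Over a one-letter alphabet a subexponential two-way
simulation is given in \cite{GMP}. Reachability algorithms for graphs of small
width, such as that of \cite{JT}, use memory which grows with the size of the
graph. Our factorizations are modelled on Simon's factorization forests
\cite{Sim}. A deterministic version of these appears in \cite{Co}, and forests of
small height for matrices over a field appear in \cite{AGLSW}. Chains of regular
$\mathcal{J}$-classes have quadratic length already for binary relations
\cite{Je}, so we organize the factorization by a coarser invariant. For usual
binary relations this invariant is the tropical rank of \cite{DSS}. Our passage
from automata to Brauer diagrams follows \cite{OA} and goes back to
\cite{Sip,LMT}. From \cite{MM} we use only the undeformed composition and the
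embedding of binary relations.

Section~\ref{s2} introduces the rank and two notions of approximation.
Section~\ref{s3} explains how we assemble automata from subroutines. In
Section~\ref{s4} we evaluate products along a given factorization, and in
Section~\ref{s5} we construct the factorization. The three results listed
above are deduced in Section~\ref{s6}.

\section{Rank and approximation}\label{s2}

All constants implied by the $O$-notation are absolute.

\subsection{Words of partitioned binary relations}\label{s2.1}

Let $Y$ be a set with $n$ elements. A {\em partitioned binary relation} (PBR) on
$Y$ is a binary relation on the disjoint union of two copies of $Y$, the domain
and the codomain. To compose a sequence of PBRs, identify the codomain of each
with the domain of the next. A pair $(a,b)$ of outer points belongs to the
composite if some sequence of edges leads from $a$ to $b$ without using the same
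factor twice in succession. This defines the monoid $\PB_n$, see
\cite[Section~2]{MM}.

We use an oriented form of this definition. Fix a finite set $X=X^+\sqcup X^-$
and a power of two $N\geq 4$ with $N>|X|$. A {\em word}
$w=\alpha_1\cdots\alpha_L$ consists of {\em layers} $V_0,\dots,V_L$, which are
subsets of disjoint copies of $X$ drawn from left to right, and {\em letters}
\begin{displaymath}
\alpha_i\subset (V_{i-1}^+\sqcup V_i^-)\times(V_i^+\sqcup V_{i-1}^-).
\end{displaymath}
We regard $w$ as a directed graph. Its {\em width} is $\max_i|V_i|$, and a
{\em factor} is the word between two of its layers. The vertices in
$V_0^+\sqcup V_L^-$ are the {\em entrances} of $w$, and those in
$V_L^+\sqcup V_0^-$ are its {\em exits}. The {\em product} $[w]$ is the letter
consisting of all pairs $(a,b)$ such that the entrance $a$ reaches the exit $b$
in $w$. It has fewer than $N^2$ elements. Replacing a factor by its product does
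not change reachability among the remaining vertices.

If all layers equal $X=Y\times\{+,-\}$, then letters are the same as PBRs on $Y$.
The signs force a walk to change the letter at every step, so $[w]$ is the
composite defined above.

\subsection{Independent walks and rank}\label{s2.2}

A {\em positive crossing} of $w$ is a walk from $V_0^+$ to $V_L^+$, and a
{\em negative crossing} is a walk from $V_L^-$ to $V_0^-$. A crossing of a single
letter is called a {\em through edge}. Reflection of the picture interchanges
the two signs, so we often treat only the positive one.

Let $\mathcal{P}$ be a family of walks in a directed graph $G$, each carrying a
sign. Write $P\lt P'$ if some vertex of $P$ reaches, or equals, some vertex of
$P'$. We call $\mathcal{P}$ {\em independent} in $G$ if no strongly connected
component of $(\mathcal{P},\lt)$ contains two members of the same sign. The
{\em rank} $\rk(w)$ is the largest size of an independent family of crossings
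of $w$.

\begin{lemma}\label{lembasic}
\begin{enumerate}[$($a$)$]
\item A walk from $V_x$ to $V_y$, where $x<y$, contains a positive crossing of
every factor between these layers. For consecutive factors these crossings can
be chosen in order along the walk.
\item Independent walks of the same sign are disjoint. An independent family
stays independent if we pass to subwalks, and to a subgraph containing them.
\item Independence of crossings of $w$ depends only on their ends and on $[w]$.
\item The rank of $w$ equals that of $[w]$. It does not exceed the size of any
layer or the rank of any factor.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), stop at the first visit to the right layer of the factor, and start at
the last preceding visit to its left layer. Claim (b) is immediate. For crossings,
$P\lt P'$ means that the start of $P$ reaches the end of $P'$, which gives (c).
Claim (d) follows from the other three.
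\end{proof}

\subsection{Stations}\label{s2.3}

A subset $S$ of a layer of $w$, other than the last layer, is a {\em station} if
every crossing of $w$ can be replaced by a crossing with the same ends which
passes through a vertex of $S$ of its own sign.

\begin{lemma}\label{lemstation}
If $w$ is a concatenation of $2N^4$ factors of rank at most $k$, then the first
layer of one of these factors contains a station of $w$ of size at most $k$.
\end{lemma}

\begin{proof}
Choose a crossing $P_u$ for each of the fewer than $N^2$ through edges of $[w]$.
Choose on $P_u$, in order, a crossing $P_u^j$ of the $j$-th factor, for all $j$.
Fix $u$ and $v$. The part of $P_v$ reachable from the start of $P_u$ is a final
segment. Hence there is at most one $j$ for which the start of $P_u$ reaches
some, but not all, vertices of $P_v^j$. Likewise, there is at most one $j$ for
which some, but not all, vertices of $P_v^j$ reach the end of $P_u$. Take $j$
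which is not exceptional in either sense for any $u,v$.

Consider $\lt$ on the walks $P_u^j$ inside the $j$-th factor. Suppose that $P_u^j$
and $P_v^j$ lie in one strongly connected component. Following $\lt$-paths
between them and using the choice of $j$, we see that every vertex of $P_v^j$ is
reachable from the start of $P_u$ and reaches the end of $P_u$. In each component
choose one walk of each sign which occurs there. The chosen walks are
independent, so there are at most $k$ of them. Their ends in the first layer of
the factor form a station.
\end{proof}

Let $W_1\cdots W_r$ be a word cut into factors, and let $S_i$ be a station of
$W_i$. The {\em narrowed word} $w'$ has layers $S_1,\dots,S_r$. Its letter between
$S_i$ and $S_{i+1}$ consists of all pairs of an entrance and an exit which are
joined by a walk in $W_iW_{i+1}$. For $i<j$ denote by $w'_{ij}$ the factor of
$w'$ between $S_i$ and $S_j$.

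\begin{lemma}\label{lemnarrow}
An entrance of $w'_{ij}$ reaches an exit of $w'_{ij}$ in this word if and only if
it does so in $W_i\cdots W_j$. Moreover, $\rk(W_i\cdots W_j)\leq\rk(w'_{ij})$.
\end{lemma}

\begin{proof}
A walk in $w'_{ij}$ expands to a walk in $W_i\cdots W_j$. Conversely, cut a walk
in $W_i\cdots W_j$ into maximal pieces with edges in a single $W_l$. Whenever
$i<l<j$ and the piece is a crossing of $W_l$, reroute it through a vertex of
$S_l$ of its sign and break the walk at that vertex. The other pieces in such a
$W_l$ return to the side from which they entered. Hence each part of the broken
walk lies in some $W_lW_{l+1}$, starts in $S_l^+\sqcup S_{l+1}^-$ and ends in
$S_{l+1}^+\sqcup S_l^-$. It therefore gives an edge of $w'_{ij}$.

Now take independent crossings of $W_i\cdots W_j$ and reroute each through $S_i$
and $S_j$, keeping its ends. They stay independent. By the first claim, their
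parts between $S_i$ and $S_j$ give independent through edges of $[w'_{ij}]$.
\end{proof}

\subsection{Tight and faithful approximations}\label{s2.4}

Let $\alpha$ be a letter, $\alpha'\subset\alpha$ and $\theta\in\mathbb{Z}$. A
{\em rectangle} is a set $A\times Z$, where $A$ consists of entrances and $Z$ of
exits. We call $\alpha'$
\begin{itemize}
\item {\em $\theta$-tight} if it meets every rectangle which meets $\alpha$ and
satisfies $|A|+|Z|\geq\theta$;
\item {\em $\theta$-faithful} if it meets every rectangle which meets $\alpha$ and
for which $\alpha$ has an independent family of at least $\theta$ through edges,
each starting in $A$ or ending in $Z$.
\end{itemize}
Both conditions become weaker as $\theta$ grows, and for $\theta\leq0$ both mean
$\alpha'=\alpha$. Independent through edges have no common ends, so
$\theta$-tight implies $\theta$-faithful.

A set $U$ of vertices is {\em closed} in a graph if no edge leaves it. It is
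closed in a letter if and only if the letter misses the rectangle formed by the
entrances in $U$ and the exits outside $U$. We use this as follows:
\begin{equation}\label{eqclosed}
\parbox{0.84\textwidth}{if $\alpha'$ is $\theta$-faithful, $U$ is closed in
$\alpha'$, and at least $\theta$ independent through edges of $\alpha$ each lie
inside or outside $U$, then $U$ is closed in $\alpha$.}
\end{equation}

\begin{lemma}\label{lemreplace}
Let $G=E\cup\alpha_1\cup\dots\cup\alpha_r$ be a directed graph, where the
$\alpha_i$ are letters and $E$ is any set of edges. Let
$G'=E\cup\alpha'_1\cup\dots\cup\alpha'_r$, where $\alpha_i'\subset\alpha_i$ is
$\theta$-faithful. Let $\mathcal{P}$ be an independent family of at least
$\theta+2$ walks in $G$, each containing a through edge of its own sign from
every $\alpha_i$.
\begin{enumerate}[$($a$)$]
\item If $u$ precedes $v$ on a member of $\mathcal{P}$, then $u$ reaches $v$
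in $G'$.
\item Suppose that each member of $\mathcal{P}$ starts in $A$ or ends in $Z$.
If $G$ has a walk from $A$ to $Z$, then so does $G'$.
\end{enumerate}
In particular, if $\alpha_1\cdots\alpha_r$ is a word, then
$[\alpha'_1\cdots\alpha'_r]$ is a $(\theta+2)$-faithful subset of
$[\alpha_1\cdots\alpha_r]$.
\end{lemma}

\begin{proof}
Let $u$ and $v$ lie on $P$. Let $\mathcal{D}$ consist of the members which can be
reached from $P$ by a $\lt$-path and lie outside the component of $P$. The set
$C$ of vertices reachable in $G$ from members of $\mathcal{D}$ is closed in $G$
and disjoint from $P$. Let $U$ be the union of $C$ and the set of vertices
reachable from $u$ in $G'$. Then $U$ is closed in $G'$. It contains all members of
$\mathcal{D}$ and is disjoint from all members which cannot be reached from $P$.
This accounts for all members except the at most two in the component of $P$.
By \eqref{eqclosed}, $U$ is closed in $G$. Thus $v\in U\setminus C$, proving (a).

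For (b), let $U$ be the set of vertices reachable from $A$ in $G'$, and suppose
that $U$ misses $Z$. By (a), each member of $\mathcal{P}$ lies inside or outside
$U$. By \eqref{eqclosed}, $U$ is closed in $G$, so $G$ has no walk from $A$ to $Z$.
The last claim follows from (b) and Lemma~\ref{lembasic}.
\end{proof}

\begin{lemma}\label{lemtight}
Let $\alpha$ be a letter of width at most $K$ and of rank at least
$k\geq\theta+2$. Then every $\theta$-faithful $\alpha'\subset\alpha$ is
$(\theta+2K-2k)$-tight.
\end{lemma}

\begin{proof}
Take $k$ independent through edges. By Lemma~\ref{lemreplace}(a) they lie in
$\alpha'$. If $|A|+|Z|\geq\theta+2K-2k$, then $A\cup Z$ contains at least $\theta$
of their $2k$ ends. If $A\times Z$ misses $\alpha'$, these ends belong to distinct
edges, and so $A\times Z$ misses $\alpha$.
\end{proof}

Tight approximations neither destroy nor create large independent families.

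\begin{lemma}\label{lemflat}
Let $w^\flat$ be obtained from $w$ by replacing each letter by a $\sigma$-tight
subset.
\begin{enumerate}[$($a$)$]
\item We have $\rk(w)\leq\max(\sigma+1,\rk(w^\flat))$.
\item An independent family of at least $\sigma$ crossings of $w^\flat$ is
independent in $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w$ has at least $\sigma+2$ independent crossings, then by
Lemma~\ref{lemreplace}(a) the word $w^\flat$ has crossings with the same ends.
They are independent, which proves (a).

For (b), fix a member $P$. Let $U$ be the set of vertices reachable in $w^\flat$
from the members to which a $\lt$-path, computed in $w^\flat$, leads from $P$.
Each member lies inside or outside $U$. In every letter the members contain
through edges with no common ends, so the rectangle defined by $U$ satisfies
$|A|+|Z|\geq\sigma$. Hence $U$ is closed in $w$. Thus $\lt$ has the same transitive
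closure in $w$ as in $w^\flat$.
\end{proof}

\section{Two-way automata with tables}\label{s3}

A {\em two-way automaton} has a finite set of states and one read-only head,
which starts on the left of two endmarkers enclosing the input. In one step it
reads the current symbol, changes its state, and moves left, moves right or
stays. It accepts if some computation reaches an accepting state.

A {\em table} assigns to every cell of every input a list of $N^{O(1)}$ bits. A
{\em program with memory $s$} is a deterministic two-way automaton with at most
$2^s$ states which may also, in one step, consult one bit of a previously
defined table at the current cell. We define new tables in two ways.
\begin{itemize}
\item By a program with memory $s\geq1$ which, started at any cell with the
address of a bit, halts at the same cell with the value of this bit. The
{\em cost} of such a table is $s$.
\item By a {\em counter}, which records, modulo a fixed number of size $N^{O(1)}$,
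how many cells to the left have a given bit of an earlier table equal to $1$.
Its cost is the number $O(\log N)$ of bits recorded.
\end{itemize}

\begin{lemma}\label{lemtables}
A program with memory $s$ over a sequence of tables of total cost $c$ can be
simulated by a two-way deterministic automaton with $2^{O(s+c)}$ states.
\end{lemma}

\begin{proof}
Eliminate the last table, say of cost $c'$. If it is given by a program, replace
each consultation by a call of this program, retaining the state of the caller.
If it is a counter, keep its value in the state and update it at each move by
consulting the earlier table. In both cases we obtain a program over the
remaining tables, and the number of states is multiplied by at most
$2^{c'+O(1)}$. Now repeat.
\end{proof}

A word is {\em stored} if its layers are placed, in order, at distinct cells, and
the tables specify these cells, the layers, and at each layer the next letter.
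We will often keep an offset of at most $N^{O(1)}$ layers from some distinguished
set of layers. This takes $O(\log N)$ bits and lets the head return to its
starting cell.

We need two standard algorithms. Reachability in a directed graph with
$N^{O(1)}$ vertices can be decided with memory $O(\log^2N)$, given a subroutine
which tests edges; this is Savitch's algorithm \cite{Sa}. The determinant of a
matrix of size at most $N$ over $\mathbb{F}_2$ can be computed with memory
$O(\log^2N)$, given a subroutine for its entries, see \cite{Be,Bo}.

\section{Evaluation of products}\label{s4}

In this section we compute faithful approximations of products, assuming that a
suitable factorization is stored.

\subsection{Products of reflexive letters}\label{s4.1}

Let $\gamma_1\cdots\gamma_q$ be a word all of whose layers are copies of a signed
set $\Sigma$ with $k$ elements. Identify the entrances and the exits of each
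letter with $\Sigma$. Fix $\theta\leq k$. Suppose that for $\theta\leq\tau\leq k$
we are given $\tau$-tight subsets $\gamma_j^\tau\subset\gamma_j$, each containing
all pairs $(c,c)$.

A {\em label} is a triple $(c,c',\tau)$ with $c\neq c'$ in $\Sigma$ and
$\theta\leq\tau\leq k$. It {\em occurs} at the place $j$ if
$(c,c')\in\gamma_j^\tau$. We also have labels $(*,c,k)$ and $(c,*,k)$. For positive
$c$ they occur at the places $0$ and $q+1$, respectively, and for negative $c$ at
$q+1$ and $0$. A {\em sweep} of length $h\geq1$ is a sequence of labels
\begin{displaymath}
(c_0,c_1,\tau_0),\ (c_1,c_2,\tau_1),\ \dots,\ (c_h,c_{h+1},\tau_h)
\end{displaymath}
with the following properties:
\begin{enumerate}[(I)]
\item\label{w1} $c_1,\dots,c_h\in\Sigma$ have the same sign, and each of
$c_0,c_{h+1}$ is $*$ or has the opposite sign;
\item\label{w2} the labels occur at strictly increasing places if $c_1$ is
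positive, and at strictly decreasing places if $c_1$ is negative;
\item\label{w3} $h\leq\tau_i-\theta+2$ for all $i$.
\end{enumerate}
For each sweep draw an arrow from its first label to its last label. Let $\rho'$
be the set of pairs $(a,b)$ such that these arrows lead from $(*,a,k)$ to
$(b,*,k)$. Condition \eqref{w3} says that long sweeps may use only coarse
approximations. The next statement shows that this is enough.

\begin{proposition}\label{propsweep}
The set $\rho'$ is a $\theta$-tight subset of $\rho:=[\gamma_1\cdots\gamma_q]$.
\end{proposition}

\begin{proof}
Suppose that the arrows lead from $(*,a,k)$ to a label $(c,c',\tau)$ with
$c,c'\in\Sigma$. We claim that $a$ reaches the exit $c'$ of the first letter at
which this label occurs if $c'$ is positive, and of the last such letter if $c'$
is negative. Indeed, consider a sweep with $c_1$ positive, whose first label
satisfies the claim or is $(*,a,k)$. Using the edges $(c_i,c_i)$ to move right, we
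can follow all its labels in turn. We can also stay on $c_h$ until the last
occurrence of the last label, or until the exit of the word if $c_{h+1}=*$. This
proves the claim by induction and shows that $\rho'\subset\rho$.

Let $A\times Z$ meet $\rho$, with $|A|+|Z|\geq\theta$. If $a\in A\cap Z$, then
$(*,a,k),(a,*,k)$ is a sweep and we are done. So assume $A\cap Z=\varnothing$.
Call an edge $(c,c')$ with $c\neq c'$ a {\em hop}, and take a walk from $A$ to $Z$
with the least number $r$ of hops. Let its $\nu$-th hop be $(a_{\nu-1},a_\nu)$, in
the letter $\gamma_{j_\nu}$. Cut $0,1,\dots,r$ into maximal {\em runs} on which
$a_\mu$ has constant sign, and call $1,\dots,r-1$ the {\em inner} indices. By
minimality, the $a_\mu$ in one run are distinct, and $a_\mu\notin A\cup Z$ for
inner $\mu$.

Fix $\nu$. Among the runs containing $\nu-1$ or $\nu$ choose one with the largest
number $u$ of inner indices, and let $I$ be its union with $\{\nu-1,\nu\}$. Put
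\begin{displaymath}
\tau_\nu=\theta+u,\quad A'=A\cup\{a_\mu:\mu\in I,\ \mu<\nu\},\quad
Z'=Z\cup\{a_\mu:\mu\in I,\ \mu\geq\nu\}.
\end{displaymath}
Then $\tau_\nu\leq k$ and $|A'|+|Z'|\geq\tau_\nu$. Hence
$\gamma_{j_\nu}^{\tau_\nu}$ has an edge in $A'\times Z'$. Give all elements of $A$
the index $0$ and all elements of $Z$ the index $r$, and let this edge go from
index $\mu$ to index $\mu'$. Within a run the walk moves in one direction.
Therefore the start of this edge is reachable from $A$ with $\mu$ hops, and its
end reaches $Z$ with $r-\mu'$ hops. Minimality of $r$ forces $\mu=\nu-1$ and
$\mu'=\nu$.

Thus, after possibly replacing $a_0$ by another element of $A$ and $a_r$ by
another element of $Z$, the $\nu$-th hop lies in $\gamma_{j_\nu}^{\tau_\nu}$ for
every $\nu$. These replacements do not affect the grouping of inner indices into
runs. A run with $u$ inner indices has length at most $u+2\leq k-\theta+2$, and
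every hop with an end in it has $\tau_\nu\geq\theta+u$. So every run gives a
sweep, and $(a_0,a_r)\in\rho'$.
\end{proof}

\subsection{Cables}\label{s4.2}

Let $B=B_1\cdots B_m$ be a word cut into factors, called its {\em children}. The
layers bounding the children are the {\em joints} $0,1,\dots,m$. The
{\em position} of a vertex is $i$ if it lies in the joint $i$, and $i-\frac12$ if
it lies strictly inside $B_i$. We call $B$ a {\em cable of defect $\delta$} if it
is equipped with independent crossings $P_1,\dots,P_k$, called {\em strands}, such
that:
\begin{enumerate}[(I)]
\setcounter{enumi}{3}
\item\label{c1} every factor made of $\delta$ consecutive children has rank at
most $k$;
\item\label{c2} on a positive strand the position never falls more than $\delta$
below an earlier value, and on a negative strand it never rises more than
$\delta$ above an earlier value;
\item\label{c3} for $\delta<i<m-\delta$ each strand has a distinguished visit, its
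{\em mark}, to a vertex of its own sign in the joint $i$, and the marks occur on
the strand in monotone order.
\end{enumerate}
A {\em link} of $B_i$ is the pair of marks of one strand in the joints $i-1$ and
$i$, directed along the strand. A link need not belong to $[B_i]$, because the
strand may leave $B_i$ between these marks. The defect of a cable can always be
increased, by forgetting the outer marks. We fix
\begin{displaymath}
p:=3N^2,\qquad M:=2N^4p.
\end{displaymath}

\begin{lemma}\label{lemfew}
There is a number $R=N^{O(1)}$, with $R\geq M$, having the following property.
Let $B$ be a cable of defect $p$, and let $\Gamma$ be the word whose $i$-th letter
is the union of $[B_i]$ and the links of $B_i$. Then every pair in $[B]$ is joined
by a walk in $\Gamma$ whose edges other than links lie in at most $R$ letters.
\end{lemma}

\begin{proof}
Replace each child by its product. Let $J$ consist of $M$ consecutive children
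between two marked joints, and let $\pi$ be a positive crossing of $J$ in
$\Gamma$. We claim that there is a positive strand $P$ such that the start of
$\pi$ reaches the mark of $P$ at the right end of $J$, and the mark of $P$ at the
left end of $J$ reaches the end of $\pi$, in both cases by a walk with at most
$\ell:=N(M+2p+1)$ edges.

Expand the links in $\pi$ along the strands. Consider this walk together with the
$k$ parts of the strands between their marks at the ends of $J$. By \eqref{c2},
all these walks stay within distance $p$ of $J$. Each contains a crossing of $J$
of its own sign. By \eqref{c1} and Lemma~\ref{lemstation}, two of these $k+1$
crossings have the same sign and can be rerouted through the same vertex. The
start of each of the two then reaches the end of the other inside $J$. As the
strands are independent, one of the two comes from $\pi$. This gives the required
walks within distance $p$ of $J$. Shortening them to simple paths proves the
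claim.

Put $g=M+2\ell+1$ and $R=((N+2)g)^2$. Call an edge of $\Gamma$ {\em ordinary} if it
is not a link. Join the given pair by a walk with the fewest ordinary edges, and
suppose that these lie in more than $R$ letters. By the Erd\H{o}s--Szekeres
theorem, the walk contains, in this order, ordinary edges
$e_0,\dots,e_{(N+2)g}$ whose letters are strictly monotone, say increasing. For
$1\leq l\leq N$ let $J_l$ consist of the $M$ children following that of $e_{lg}$.
These factors are disjoint and lie between marked joints. Between $e_{lg}$ and
$e_{lg+M+1}$ the walk contains a positive crossing $\pi_l$ of $J_l$.

Since $k<N$, the claim gives the same strand for some $l<l'$. We can then go from
the start of $\pi_l$ to this strand, follow its links, and go to the end of
$\pi_{l'}$, using at most $2\ell$ ordinary edges. The part of the walk so replaced
contains the $2\ell+1$ ordinary edges $e_{lg+M+1},\dots,e_{(l+1)g}$. This
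contradicts minimality.
\end{proof}

\subsection{Evaluation along a forest}\label{s4.3}

Put $\Lambda:=N^2R+1$. Consider a chain $D_0\supset D_1\supset\dots\supset D_H$ of
sets of layers of a word $w$, not necessarily distinct, where $D_0$ consists of
all layers and $D_H$ contains the first and the last one. A {\em block of level
$j$} is a factor between consecutive members of $D_j$. Its children are the blocks
of level $j-1$ in it. Blocks of level $H$ are {\em top} blocks. A block is
{\em long} if it has more than $3\Lambda$ children.

We call the chain a {\em forest of height $H$ and defect $\delta$} if every long
block is a cable of defect $\delta$. The forest is {\em stored} if the tables
specify the sets $D_j$ and, at the first layer of each child of a long block, the
links of this child. The strands themselves are not stored.

\begin{theorem}\label{thmeval}
Suppose that a word of width at most $K<N$ is stored together with a forest of
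height $H$ and defect $p$. Let $\theta\leq K$, where $1\leq H=O(N)$ and
$|\theta|=O(N)$. There is a program with memory
\begin{displaymath}
O\big(H\log^2N+(K-\theta)\log N\big)
\end{displaymath}
which, started at the first layer of a block $B$ of a given level, decides
membership in a $\theta$-faithful subset $\langle B\rangle_\theta$ of $[B]$ and
returns to this layer.
\end{theorem}

\begin{proof}
We define $\langle B\rangle_\theta$ by induction on the level, and then count the
memory. At level $0$ take the letter itself. Otherwise let $B_1,\dots,B_m$ be the
children, and write $\alpha_i=[B_i]$ and $\alpha_i^\tau=\langle B_i\rangle_\tau$.
If $B$ is not long, take $[\alpha_1^{\theta-2}\cdots\alpha_m^{\theta-2}]$. This is
$\theta$-faithful by Lemma~\ref{lemreplace}.

Let $B$ be long, with $k$ strands, which we regard as walks in
$\alpha_1\cdots\alpha_m$. By \eqref{c1}, $\rk(B)=k$, so for $k<\theta$ we may take
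the empty set. Assume $k\geq\theta$. We will use the following observation.
\begin{equation}\label{eqmargin}
\parbox{0.84\textwidth}{Let $x<y$ be marked joints. If $u$ precedes $v$ on the
part of a strand between its marks at $x$ and $y$, then $u$ reaches $v$ in any
graph which contains a $(k-2)$-faithful subset of each $\alpha_i$ between the
joints $x-p-1$ and $y+p+1$.}
\end{equation}
Indeed, by \eqref{c2}, the crossing of this factor constructed in
Lemma~\ref{lembasic}(a) contains the part in question. So
Lemma~\ref{lemreplace}(a) applies.

{\em Step 1: reflexive letters.} Fix a residue $z$ modulo $\Lambda$. Let
$x_0<\dots<x_q$ be the marked joints congruent to $z$; here $q\geq1$. For
$1\leq j\leq q$ let $F_j$ be the graph consisting of the $\alpha_i$ with
$x_{j-1}<i\leq x_j$, together with the $\alpha_i^{k-2}$ for the next $p+1$
children on each side. For $\theta-2\leq\tau\leq k$ let $F_j^\tau$ be obtained from
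$F_j$ by replacing each $\alpha_i$ with $x_{j-1}<i\leq x_j$ by
$\alpha_i^{\min(\tau,k-2)}$. Reachability in $F_j$ and in $F_j^\tau$ defines letters
$\gamma_j\supset\gamma_j^\tau$ between the marks at $x_{j-1}$ and the marks at
$x_j$. Identify the marks in each joint with the set $\Sigma$ of strands. By
\eqref{eqmargin}, $\gamma_j^\tau$ contains all pairs $(c,c)$.

We check that $\gamma_j^\tau$ is $\tau$-tight. Let $A\times Z$ miss it, with
$|A|+|Z|\geq\tau$. Then $A$ and $Z$ are disjoint in $\Sigma$. Let $U$ be the set of
vertices reachable from $A$ in $F_j^\tau$. By \eqref{eqmargin}, the part between
the marks at $x_{j-1}$ and $x_j$ lies inside $U$ for a strand in $A$, and outside
$U$ for a strand in $Z$. These parts contain independent through edges of each
$\alpha_i$ with $x_{j-1}<i\leq x_j$. By \eqref{eqclosed}, $U$ is closed in $F_j$,
so $A\times Z$ misses $\gamma_j$.

Proposition~\ref{propsweep}, with $\theta-2$ in place of $\theta$, now gives a
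$(\theta-2)$-tight subset $\rho'$ of $\rho=[\gamma_1\cdots\gamma_q]$.

{\em Step 2: the approximation.} Call $\alpha_i$ {\em outer} if $i\leq x_0$ or
$i>x_q$. Let $E$ be the union of the $\alpha_i^{k-2}$ for the $p+1$ children after
the joint $x_0$ and the $p+1$ children before the joint $x_q$. Let $G_z$ be the
union of $E$, $\rho$ and the outer letters. Let $G'_z$ be obtained by replacing
$\rho$ by $\rho'$ and each outer $\alpha_i$ by $\alpha_i^{\theta-2}$. Define
$\langle B\rangle_\theta$ as the set of pairs of an entrance and an exit of $B$
which are joined in $G'_z$ for some $z$. Every edge of $G_z$ represents a walk in
$B$, so $\langle B\rangle_\theta\subset[B]$.

For every pair in $[B]$ choose a walk as in Lemma~\ref{lemfew}. Since
$\Lambda>N^2R$, there is a $z$ such that these walks use only links in the children
with index congruent to $z$. They then meet the joints $x_j$ only in marks. By
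\eqref{eqmargin}, their maximal pieces between $x_{j-1}$ and $x_j$ give edges of
$\gamma_j$, and links in the outer children can be replaced by walks in $G_z$. So
for this $z$ every pair in $[B]$ is joined in $G_z$.

Consequently, independent through edges of $[B]$ are realized by independent
walks in $G_z$. As $x_q-x_0>2p+2$, each of these walks contains a through edge of
its sign from $\rho$ and from every outer letter. By Lemma~\ref{lemreplace}(b),
$\langle B\rangle_\theta$ is $\theta$-faithful.

{\em Step 3: the program.} The program is recursive. If $B$ is not long, it runs
Savitch's algorithm and tests edges by calls on the children. If $B$ is long, it
finds $k$ by counting links and, for each $z$, runs Savitch's algorithm on $G'_z$.
The vertices of $G'_z$ lie within $O(\Lambda)$ children of the ends of $B$, and
$x_q$ is located by counting children modulo $\Lambda$. An edge of $\rho'$ is
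tested by Savitch's algorithm on the graph of labels, where strands are named by
their marks at $x_0$.

To test an arrow between labels, the program enumerates the sequences with these
first and last labels which satisfy \eqref{w1} and \eqref{w3}. It checks
\eqref{w2} by one greedy scan of $\gamma_1,\dots,\gamma_q$, reading the sequence
backwards if $c_1$ is negative. During the scan it uses the links to maintain the
current marks of the strands in the sequence. The index $j$ is not stored: it is
represented by the position of the head. Whether a label occurs at $j$ is tested
by Savitch's algorithm on $F_j^\tau$, using offsets from $x_{j-1}$. After the scan
the head returns to the first layer of $B$.

Apart from recursive calls, all this takes $O(\log^2N+h\log N)$ bits, where $h$ is
the length of the current sequence. Testing a label with third entry $\tau_i$
makes only calls with parameters $\tau\geq\min(\tau_i,k-2)\geq\tau_i-2$. Condition
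\eqref{w3} reads $h\leq\tau_i-\theta+4$, so $h\leq\tau-\theta+6$ during such a call.
Hence, for an absolute constant $C$, a call with parameter $\theta$ makes calls
with parameters $\theta-2\leq\tau\leq K$, and during each of them it retains at
most
\begin{displaymath}
C\log^2N+C(\tau-\theta+2)\log N
\end{displaymath}
bits. The innermost call satisfies the same bound with $\tau=K$. There are at most
$H+1$ nested calls, and the differences $\tau-\theta$ telescope. This gives the
stated bound.
\end{proof}

\section{Construction of forests}\label{s5}

This section is devoted to the proof of the following statement. Put
$\delta_t:=2N^2+4t$, so that $\delta_t\leq p$ whenever $2^t\leq N$.

\begin{theorem}\label{thmforest}
Let $d=2^t\leq K+1\leq N$, and let a word $w$ of width at most $K$ be stored. By
adding tables of total cost $O((t+1)d\log^2N)$ one can store a forest on $w$ of
height $2d-1$ and defect $\delta_t$ such that
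\begin{enumerate}[$($a$)$]
\item every long block has more than $K-d$ strands;
\item every factor made of $\delta_t$ consecutive top blocks has rank at most
$K-d$.
\end{enumerate}
\end{theorem}

We argue by induction on $t$, for all $K$ simultaneously. The programs used
depend on $N$, $K$ and $t$, but not on the input.

\subsection{Factors of full rank}\label{s5.1}

Let $t=0$. Call a letter {\em full} if it has rank $K$. In a full letter, $K$
independent through edges form a perfect matching between the two layers. It is
the only perfect matching by through edges, as a second one would produce a
$\lt$-cycle among edges of one sign. Hence the matrix of through edges has
determinant $1$ over $\mathbb{F}_2$, and the matching consists of the edges whose
deletion makes the determinant vanish (compare \cite{KVV}). For any letter with
two layers of size $K$ we can compute this set of edges and check whether it is an
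independent perfect matching. So a table of cost $O(\log^2N)$ records the full
letters and their matchings.

In a factor $J$ made of full letters, the matchings join into $K$ strands. For a
letter $\alpha_i$ of $J$ let $\Delta_i$ be the set of pairs $(c,c')$ of distinct
strands such that $\alpha_i$ has an edge from $c$ to $c'$. If $J$ has $K$
independent crossings, then each of them has exactly one vertex of its sign in
every layer, and the through edges joining these vertices form the matchings. So
these crossings have the same ends as the strands. Therefore $\rk(J)=K$ if and
only if the strands are independent. Since the strands cover all vertices, this
holds if and only if no strongly connected component of the union of the
$\Delta_i$ over $J$ contains two strands of the same sign.

For a full letter $\alpha_i$ and $e\in\Delta_i$, let $J(i,e)$ be the longest factor
of full letters which ends with $\alpha_i$ and in which $e$ does not occur before
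$\alpha_i$. Call $\alpha_i$ {\em critical} if it is not full, or if
$\rk(J(i,e))<K$ for some $e\in\Delta_i$. As blocks of level $1$ take the single
critical letters and the maximal factors made of non-critical letters.

A factor made of non-critical letters has rank $K$. Otherwise take a minimal
factor $\alpha_{i'}\cdots\alpha_i$ of it with smaller rank. Then $i'<i$, and
$\Delta_i$ contains a pair $e$ which is absent from
$\Delta_{i'},\dots,\Delta_{i-1}$. Thus $J(i,e)$ contains this factor and $\alpha_i$
is critical, a contradiction. So every long block is a cable with $K$ strands,
whose links are the matching edges. This gives (a).

Any $2N^2$ consecutive blocks contain at least $N^2>K^2$ critical letters. Either
one of these is not full, or two of them, say $\alpha_{i'}$ and $\alpha_i$ with
$i'<i$, are critical because of the same pair $e$. In the latter case $J(i,e)$ lies
to the right of $\alpha_{i'}$. In both cases the blocks contain a factor of rank
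less than $K$, which gives (b).

Finally, a program can move inside $J(i,e)$ while following the two strands of
$e$. It then recognizes both ends of $J(i,e)$; in particular, $\alpha_i$ is the
only letter there in which $e$ occurs. It can test whether a given pair of strands
lies in some $\Delta_l$ within $J(i,e)$ by a scan which follows two more strands,
and then return to $\alpha_i$. By Savitch's algorithm, the critical letters are
recorded by a table of cost $O(\log^2N)$. This settles the case $t=0$.

\subsection{Doubling}\label{s5.2}

Assume the theorem for $d=2^t$, and let $2d\leq K+1$. Apply it to $w$ and call the
resulting forest $\mathcal{F}$. Put
\begin{displaymath}
\sigma:=K-2d-1,\qquad\theta:=\sigma-2d.
\end{displaymath}
The word $w$ is a concatenation of the maximal long blocks of $\mathcal{F}$ and the
letters which lie in no long block. Let $w^\flat$ be obtained by replacing each
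maximal long block $B$ by the single letter $\langle B\rangle_\theta$. By (a) and
Lemma~\ref{lemtight}, this letter is a $\sigma$-tight subset of $[B]$. So
Lemma~\ref{lemflat} compares any factor $J$ made of top blocks with the
corresponding factor $J^\flat$ of $w^\flat$. In particular,
\begin{equation}\label{eqrank}
\max(K-2d,\rk(J))=\max(K-2d,\rk(J^\flat)).
\end{equation}
The products $[B^\flat]$ for the top blocks $B$ form a table of cost
$O(d\log^2N)$. Indeed, descend through the blocks which are not long by Savitch's
algorithm, and apply Theorem~\ref{thmeval} on meeting a long block. Both the
height and $K-\theta$ are $O(d)$.

Using a counter, group the top blocks into consecutive factors $W_1,\dots,W_r$ of
$M$ blocks each, leaving fewer than $M$ at the end. By (b) and \eqref{eqrank}, each
$W_i^\flat$ is a concatenation of $2N^4$ factors of rank at most $K-d$. By
Lemma~\ref{lemstation}, it has a station $S_i$ of size at most $K-d$ in the first
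layer $V_{x_i}$ of one of its top blocks. Enlarging $S_i$ if necessary, we may
also assume that $|V_{x_i}\setminus S_i|\leq d$.

Such a set is described by its complement in $O(d\log N)$ bits. Whether it is a
station is decided by Savitch's algorithm from the table of the $[B^\flat]$. We
let $(x_i,S_i)$ be the first successful candidate in a fixed enumeration. Let $w'$
be the narrowed word of $W_1^\flat\cdots W_r^\flat$. It has width at most $K-d$,
and its letters are again computed by Savitch's algorithm. Thus $w'$ can be stored,
with $S_i$ at the cell of $V_{x_i}$, at cost $O(d\log^2N)$.

Apply the inductive assumption to $w'$, with $K-d$ in place of $K$. We obtain a
forest $\mathcal{F}'$ given by sets $D'_0\supset\dots\supset D'_{2d-1}$. Regard
each $D'_j$ as a set of layers of $w$, adjoin the first and the last layer of $w$,
and append these sets to $\mathcal{F}$. If $r\leq1$, append instead $2d$ copies of
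the set consisting of the first and the last layer. The resulting chain has
height $4d-1$.

\subsection{Verification}\label{s5.3}

The blocks defined by $D'_0$ have at most $2M$ children, so they are not long.
Every new long block therefore comes from a long block of $\mathcal{F}'$, with
corresponding children. We keep its links unchanged. We have to show that it is a
cable of defect $\delta_{t+1}=\delta_t+4$ in the original word $w$, and to check
(a) and (b). For $r\leq1$ there is nothing to prove.

By Lemma~\ref{lemnarrow} and \eqref{eqrank}, for $i<j$ we have
\begin{equation}\label{eqpull}
\rk(W_i\cdots W_j)\leq\max(K-2d,\rk(w'_{ij})).
\end{equation}
Take $\delta_t+2$ consecutive blocks of one of the new levels. The middle
$\delta_t$ of them correspond to a factor $w'_{ij}$, and all of them together
contain $W_i\cdots W_j$. Hence \eqref{eqpull} and property (b) of $\mathcal{F}'$
give (b) with $2d$ in place of $d$. A long block of $\mathcal{F}'$ has $k>K-2d$
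strands, so the same argument gives condition \eqref{c1} for the corresponding
block $B$ of $w$, with this $k$.

It remains to construct $k$ strands in $B$. Let $B$ correspond to $w'_{ij}$ and
have $m$ children. Take a strand in $w'_{ij}$, say a positive one. Expand each of
its edges, lying between $S_l$ and $S_{l+1}$, to a walk in
$W_l^\flat W_{l+1}^\flat$. From the resulting walk extract a crossing of $B^\flat$
as in Lemma~\ref{lembasic}(a). Suppose that $P\lt P'$ holds in $B^\flat$ for two
crossings obtained in this way. Then the start of the first original strand
reaches the end of the second in $W_i^\flat\cdots W_j^\flat$, and hence in
$w'_{ij}$ by Lemma~\ref{lemnarrow}. So our $k$ crossings are independent in
$B^\flat$. Since $k\geq\sigma$, Lemma~\ref{lemflat}(b) shows that their expansions
to crossings of $B$ are independent in $B$. These are the new strands.

Give the vertices to the left and to the right of $B$ the positions $0$ and $m$,
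respectively. The factor $W_lW_{l+1}$ does not extend beyond $V_{x_{l-1}}$ or
$V_{x_{l+2}}$, where these are defined. So the position of every vertex in the
expansion of an edge differs by at most $2$ from that of the start of this edge.
Thus the expanded walks satisfy \eqref{c2} with $\delta_t+4$, even before the
crossings are extracted. For a positive strand, the extraction discards an
initial part ending at position $0$ and a final part starting at position $m$.
By \eqref{c2}, these parts contain no mark in a joint $x$ with
$\delta_t+4<x<m-\delta_t-4$. This gives \eqref{c3}. Hence $B$ is a cable with
$k>K-2d$ strands, and (a) holds.

If $c_t$ denotes the cost of the construction for $t$, we have shown that
\begin{displaymath}
c_0=O(\log^2N),\qquad c_{t+1}\leq 2c_t+O(2^t\log^2N).
\end{displaymath}
Therefore $c_t=O((t+1)2^t\log^2N)$, and Theorem~\ref{thmforest} is proved.\qed

\section{Determinization and Brauer monoids}\label{s6}

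Throughout this section $n\geq2$.

\subsection{Products of partitioned binary relations}\label{s6.1}

\begin{theorem}\label{thmprod}
Let $a$ and $b$ be any of the $2n$ points on which the elements of $\PB_n$ are
defined. There is a two-way deterministic automaton over the alphabet $\PB_n$, with
$2^{O(n\log^3n)}$ states, which halts on every input and accepts exactly those
sequences whose composite contains $(a,b)$.
\end{theorem}

\begin{proof}
Let $N$ be the least power of two exceeding $2n$. The empty input is treated
separately. Any other input is a word $w$ of width $2n$, which can be stored at
cost $O(\log N)$. Apply Theorem~\ref{thmforest} with $K=N-1$ and $d=N$, at cost
$O(N\log^3N)$. No word has rank at most $K-d=-1$, so there are fewer than $p$ top
blocks. Add one more level, whose only block is $w$; this block is not long. By
Theorem~\ref{thmeval} with $\theta=0$, a program with memory $O(N\log^2N)$ decides
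membership in $\langle w\rangle_0=[w]$. Now apply Lemma~\ref{lemtables}.
\end{proof}

\subsection{Two-way automata}\label{s6.2}

\begin{theorem}\label{thmdet}
Every two-way nondeterministic automaton with $n$ states, over any finite
alphabet, is equivalent to a halting two-way deterministic automaton with
$2^{O(n\log^3n)}$ states. Consequently $D(n)=2^{n^{1+o(1)}}$.
\end{theorem}

\begin{proof}
Let $Y$ consist of the states and one more point $f$. To each tape symbol,
including the endmarkers, assign a PBR on $Y$ whose domain and codomain represent
the left and the right side of the cell. From either copy of a state $q$ draw an
edge to $q'$ in the codomain, respectively the domain, if the automaton, placed on
this symbol in the state $q$, can leave the cell to the right, respectively to the
left, in the state $q'$. Draw an edge from either copy of $q$ to $f$ in the
codomain if it can reach an accepting state without leaving the cell. Finally,
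draw an edge from $f$ in the domain to $f$ in the codomain.

An input is accepted if and only if the composite of the PBRs of its cells joins
the initial state in the domain to $f$ in the codomain. The automaton of
Theorem~\ref{thmprod} for $\PB_{n+1}$ decides this. It can be run directly on the
given tape, with its own two endmarkers simulated in the finite control.

By the main theorem of \cite{OA}, for each $h\geq2$ there is a nondeterministic
automaton with $h+3$ states such that every equivalent two-way deterministic
automaton with $s$ states satisfies $4(s+2)^2\geq2^{\lfloor(h-2)/31\rfloor}$. This
gives the last claim.
\end{proof}

\subsection{Division into Brauer monoids}\label{s6.3}

The monoid $\Br_m$ consists of the perfect matchings on two rows of $m$ points,
multiplied by gluing and discarding closed loops. A monoid {\em divides} $\Br_m$
if it is a quotient of a submonoid of $\Br_m$.

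\begin{theorem}\label{thmbrauer}
The least $m$ such that $\PB_n$ divides $\Br_m$ satisfies
\begin{displaymath}
2^{\lfloor(n-2)/31\rfloor}\leq m\leq2^{O(n\log^3n)}.
\end{displaymath}
\end{theorem}

\begin{proof}
The lower bound is proved in \cite{OA} for the monoid of binary relations on $n$
points, and this monoid is a submonoid of $\PB_n$ by \cite[Subsection~3.2]{MM}.

For the upper bound, combine the $4n^2$ automata of Theorem~\ref{thmprod} into
one automaton with $s=2^{O(n\log^3n)}$ states, having an initial state for each
pair $(a,b)$. We may assume that it accepts in a single configuration, on the
right endmarker, from which there is no transition. To each tape symbol assign the
following graph. It has a vertex for each state, and an {\em outlet} vertex for
each state and each of the two directions. A transition gives an edge to the next
state if the head stays, and to the corresponding outlet if it moves. Each outlet
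has a half-edge leaving the cell in its direction, and each state has a half-edge
arriving from each side. At the endmarkers we omit the outer half-edges.

Gluing these graphs along the tape gives a graph in which every vertex has at most
one outgoing edge. The undirected component of the accepting vertex therefore
consists exactly of the vertices which lead to it, and this component is a tree.

Thicken the graph of each symbol, in a fixed way, to a surface made of discs and
bands. For an input symbol $\alpha$ there are $2s$ half-edges on each side, so the
boundary arcs of this surface define a diagram $\mu(\alpha)\in\Br_{4s}$. Choose
boundary points on the discs of the initial vertices and of the accepting vertex.
A thickened tree has connected boundary. Hence an initial configuration leads to
acceptance if and only if its point lies on the same boundary curve as the
accepting point. This depends on the input only through the product of the
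diagrams $\mu(\alpha)$ of its symbols. So this product determines the composite in
$\PB_n$, and the submonoid of $\Br_{4s}$ generated by the $\mu(\alpha)$ maps
onto $\PB_n$.
\end{proof}

We do not know whether the factor $\log^3n$ in these three theorems can be removed.

\end{document}
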